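\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,microtype}
\usepackage{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\bP}{\mathrm{bP}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\Coker}{\mathrm{Coker}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\hF}{\widehat{F}}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

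\title[Geometric monodromy of singularities]{Geometric monodromy groups of\\ isolated hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every isolated hypersurface singularity of dimension at least three, we determine which mapping classes of the Milnor fibre arise as monodromy. For surface singularities other than cusps, we show that every diffeomorphism of the Milnor fibre fixing its boundary is topologically isotopic to a monodromy.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f : (\bC^{n+1},0) \to (\bC,0)$ be a holomorphic germ with an isolated critical point of Milnor number $\mu$, and let $F$ be its Milnor fibre, a compact $2n$-manifold with boundary. Set
$$H := H_n(F;\bZ) \qquad \text{and} \qquad \Gamma := \pi_0 \Diff_\partial(F).$$
Carrying $F$ around the discriminant of a versal unfolding of $f$ produces elements of $\Gamma$, and these make up the \emph{geometric monodromy group}
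$$\Mon_f \leq \Gamma.$$

The image of this group in $\mathrm{Aut}(H)$ is known, through work of Gabrielov \cite{Gabrielov}, A'Campo \cite{ACampo}, Wajnryb \cite{Wajnryb}, Chmutov \cite{Chmutov}, Janssen \cite{Janssen}, and Ebeling \cite{Ebeling}. For plane curves the group itself was found by Portilla Cuadrado and Salter \cite{PCS}: in genus at least $5$, and outside types $A$ and $D$, it is the stabiliser of a framing. In higher dimensions there are results on the powers of a single monodromy \cite{Stevens, KK, KeatingRW}, and on the $A_2$-singularity with $n=3$ \cite{Krylov}, while the corresponding global problem has been solved by Randal-Williams \cite{RW} for smooth hypersurfaces in $\mathbb{CP}^4$. In this paper we determine $\Mon_f$ for all $f$ with $n \geq 3$.

The answer involves three invariants of a mapping class $\varphi$. The first is its \emph{variation} $H_n(F, \partial F;\bZ) \to H$. The second is its effect on the stable framing $\ell$ which $F$ receives as a level set in $\bC^{n+1}$; let $\Gamma^\ell \leq \Gamma$ consist of the classes which fix $\ell$ up to homotopy relative to $\partial F$. If $\varphi \in \Gamma^\ell$ then the open book with page $F$ and monodromy $\varphi$ can be stably framed, and its bordism class gives the third invariant, a homomorphism
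$$\beta : \Gamma^\ell \lra \Coker(J)_{2n+1} = \pi_{2n+1}^s / J(\pi_{2n+1}\SO).$$
When $n$ is even we choose the sign of the intersection form on $H$ so that vanishing cycles have square $-2$, and call an isometry \emph{positive} if it preserves the orientation of the maximal positive definite subspaces of $H \otimes \bR$. By a \emph{cusp} we mean a singularity of type $T_{p,q,r}$ with $\tfrac1p + \tfrac1q + \tfrac1r < 1$.

\begin{MainThm}\label{thm:A}
Suppose $n \geq 3$ and $\mu \geq 2$. A class $\varphi \in \Gamma$ lies in $\Mon_f$ if and only if $\varphi \in \Gamma^\ell$, $\beta(\varphi)=0$, and the relevant one of the following holds.
\begin{enumerate}[(i)]
\item If $n$ is odd and $f$ is not of type $A_\mu$ or $D_\mu$: no further condition.
\item If $n$ is odd and $f$ is of type $A_\mu$ or $D_\mu$: the variation of $\varphi$ is congruent modulo $2$ to that of a monodromy.
\item If $n$ is even and $f$ is not a cusp: the action of $\varphi$ on $H$ is positive.
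\item If $n$ is even and $f$ is a cusp: $\varphi$ acts on $H$ as some monodromy does.
\end{enumerate}
\end{MainThm}

In case (ii) the variations of monodromies modulo $2$ form a quotient of the Weyl group, and in case (iv) the image of $\Mon_f$ in $\mathrm{Aut}(H)$ is described in \cite{Gabrielov}. In case (i) the theorem amounts to an extension
$$1 \lra \Mon_f \lra \Gamma^\ell \overset{\beta}\lra \Coker(J)_{2n+1} \lra 0.$$
So for $n=3$ or $5$ the monodromy group is the whole stabiliser of the framing, as it is for curves, but for $n=7$ it is not. Apart from cusps, $\Mon_f$ has finite index in $\Gamma$ exactly when $n \not\equiv 3 \bmod 4$ (Corollary \ref{cor:index}).

Diffeomorphisms supported in a disc give a central subgroup $\Theta_{2n+1} \leq \Gamma$, the group of homotopy spheres. Write $\bP_{2n+2}$ for the subgroup of those bounding parallelisable manifolds. The first part of the next result is a counterpart for diffeomorphisms of Brieskorn's theorem on links \cite{Brieskorn}.

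\begin{MainThm}\label{thm:B}
Suppose $n \geq 3$ and $\mu \geq 2$.
\begin{enumerate}[(i)]
\item $\Mon_f \cap \Theta_{2n+1} = \bP_{2n+2}$.
\item If $n$ is odd and $f$ is not of type $A_2$, $A_3$, or $D_4$, then the intersection of all subgroups of finite index in $\Mon_f$ is $\bP_{2n+2}$.
\end{enumerate}
\end{MainThm}

The groups in (ii) are therefore not residually finite, not linear, and not virtually torsion-free. The algebraic half of the proof of Theorem \ref{thm:A} is insensitive to the dimension, and for surfaces it gives the following.

\begin{MainThm}\label{thm:C}
Suppose $n=2$ and $f$ is not a cusp. For a homeomorphism $\varphi$ of $F$ fixing $\partial F$, the following are equivalent:
\begin{enumerate}[(i)]
\item $\varphi$ is topologically isotopic, relative to $\partial F$, to a monodromy;
\item $\varphi$ is topologically isotopic, relative to $\partial F$, to a diffeomorphism;
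\item the action of $\varphi$ on $H$ is positive.
\end{enumerate}
\end{MainThm}

In particular every element of the topological Torelli group of $F$, as studied by Orson and Powell \cite{OP}, is represented by a product of Dehn twists and their inverses.

\begin{remark}
If $\mu=1$ then $\Mon_f$ is generated by one Dehn twist, which has infinite order for odd $n$; its order for even $n$ is given in \cite{KeatingRW}. Theorem \ref{thm:C} makes no claim about smooth isotopy in real dimension $4$.
\end{remark}

\noindent\textbf{Strategy.} Section \ref{sec:upper} shows that the conditions in Theorem \ref{thm:A} are necessary. The technique there, of constraining monodromy by a tangential structure and then by a bordism invariant, is that of \cite{RW}.

For sufficiency we treat separately the kernel and the image of the variation. The kernel in $\Gamma$ has been calculated by Kauffman and Krylov \cite{KK}, and in Section \ref{sec:lower1} we find the monodromies in it by recognising certain open books as Brieskorn manifolds. The image is found in Section \ref{sec:lower2}. The classical theorems do not give it directly, because $H$ is rarely unimodular: an automorphism of $H$ need not determine a variation, and the framing constrains variations in a way that is not visible on $H$. We pass to the double of $F$, whose intersection form is unimodular, and write Eichler transformations of it as products of Picard--Lefschetz transformations.

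\section{Recollections}

\subsection{The Milnor fibre}\label{sec:milnor}

We refer to \cite{Milnor, AGV} for the facts in this subsection. Let $\{f_u\}_{u \in S}$ be a miniversal unfolding of $f$, with the constant term as one of the parameters. For a Milnor ball $B$ and a small enough ball $S$, the sets $F_u := f_u^{-1}(0) \cap B$ form a smooth bundle with fibre $F$ over the complement of the discriminant $D \subset S$. Near the boundary this bundle extends over the contractible space $S$, and so is trivialised. This gives a homomorphism $\pi_1(S \setminus D) \to \Gamma$, whose image is $\Mon_f$.

The group $\Mon_f$ is generated by Dehn twists along vanishing cycles, whose homology classes form a subset $\Delta \subset H$. Each element of $\Delta$ belongs to a basis of $H$ contained in $\Delta$. For $n \geq 2$ the manifold $F$ is $(n-1)$-connected with $(n-2)$-connected boundary, and for $n \geq 3$ it is obtained from a disc by attaching $\mu$ handles of index $n$.

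If $f$ deforms to a singularity $f'$ then the Milnor fibre of $f'$ embeds in $F$, injectively on $H_n$, and extension by the identity sends $\Mon_{f'}$ into $\Mon_f$. Every singularity with $\mu \geq 2$ deforms to $A_2$, every one other than $A_1$, $A_2$, $A_3$, and $D_4$ deforms to $A_4$, and every one not of type $A_\mu$ or $D_\mu$ deforms to $E_6$.

For $\varphi \in \Gamma$ let $M(\varphi)$ be the open book formed by gluing $\partial F \times D^2$ to the mapping torus of $\varphi$. If $h \in \Mon_f$ is the monodromy of the Milnor fibration and $k \geq 1$, then
\begin{equation}\label{eq:link}
M(h^k) \text{ is the link of } f(z) + w^k.
\end{equation}
In particular $M(h)$, and so also $M(h^{-1})$, is the standard sphere.

\subsection{Variations}

Let $n \geq 2$, let $\hF := \partial(F \times [0,1])$ be the double of $F$, and let $\hH := H_n(\hF;\bZ)$. The intersection form $\lambda$ on $\hH$ is unimodular, and the first half of $\hF$ includes $H$ in $\hH$ as a primitive sublattice. Thus $\lambda$ identifies $\hH/H^\perp$ with $H^* := \Hom(H,\bZ) \cong H_n(F,\partial F;\bZ)$. Write $j : H \to H^*$ for the natural map, and $R = H \cap H^\perp$ for its kernel.

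For a primitive sublattice $L \leq \hH$ put
$$V(L) := \{ g \in \mathrm{Aut}(\hH, \lambda) \mid (g-1)\hH \subset L\}.$$
Extending a diffeomorphism of $F$ by the identity gives a homomorphism
$$\var : \Gamma \lra V(H),$$
and the map $H^* \to H$ induced by $\var(\varphi)-1$ is the usual variation of $\varphi$. We write $\cI := \mathrm{Ker}(\var)$ and $G := \var(\Mon_f)$. After multiplying $\lambda$ by a sign, the Picard--Lefschetz formula says that $G$ is generated by the maps
$$T_\delta(z) := z + \lambda(z,\delta)\delta \qquad (\delta \in \Delta),$$
where $\lambda(\delta,\delta)=-2$ if $n$ is even.

\begin{lemma}\label{lem:V}\mbox{}
\begin{enumerate}[(i)]
\item An isometry of $\hH$ lies in $V(L)$ if and only if it fixes $L^\perp$ pointwise.
\item Elements of $V(H)$ preserve $H$ and act trivially on $H^*/jH$.
\item The elements of $V(H)$ acting trivially on $H$ form the group $V(R)$. If $\{r_i\}$ is a basis of $R$, they are the maps
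$$z \longmapsto z + \sum_{i,k} c_{ik}\lambda(z,r_i)r_k$$
with $(c_{ik})$ an integer matrix, symmetric for odd $n$ and skew for even $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The identity $\lambda(gz-z, y) = \lambda(z, g^{-1}y - y)$ shows that $((g-1)\hH)^\perp$ is the fixed lattice of $g$, which gives (i). Part (ii) is immediate from $H^*/jH = \hH/(H + H^\perp)$. As $H+H^\perp$ has finite index in $R^\perp$, part (i) identifies the group in (iii) with $V(R)$. For $g \in V(R)$ the map $g-1$ factors as $\hH \to R^* \to R$, so $g$ has the stated form, and such a map preserves $\lambda$ exactly when $c_{ki} + (-1)^n c_{ik}=0$.
\end{proof}

\subsection{Homological monodromy}

We need the following results; see \cite{EbelingSurvey} for a survey. For odd $n$, a \emph{quadratic refinement} of $\lambda$ is a $\bZ/2$-valued function $q$ with $q(a+b) \equiv q(a)+q(b)+\lambda(a,b)$. There is exactly one on $H$ which takes the value $1$ on all of $\Delta$.

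\begin{theorem}[Wajnryb, Chmutov, Janssen \cite{Wajnryb, Chmutov, Janssen}]\label{thm:skew}
Let $n$ be odd and $\mu \geq 2$, and let $q$ be this quadratic refinement.
\begin{enumerate}[(i)]
\item Every isometry of $H$ acting trivially on $H^*/j(2H)$ is induced by a monodromy.
\item If $f$ is not of type $A_\mu$ or $D_\mu$, then
$$\Delta = \{\delta \in H \mid q(\delta)=1,\ \lambda(\delta,H)=\bZ\}.$$
\item If $f$ is of type $E_6$, then $H$ is unimodular of rank $6$ and every automorphism of $(H,\lambda,q)$ is induced by a monodromy.
\end{enumerate}
\end{theorem}

For (iii) see also \cite[Th\'eor\`eme 3]{Beauville}.

\begin{theorem}[Ebeling \cite{Ebeling}]\label{thm:sym}
Let $n$ be even, and $f$ not be a cusp. Every positive isometry of $H$ acting trivially on $H^*/jH$ is induced by a monodromy. If $\mu \geq 2$ then
$$\Delta = \{\delta \in H \mid \lambda(\delta,\delta)=-2,\ \lambda(\delta,H)=\bZ\}.$$
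\end{theorem}

Of cusps we only need to know that, for even $n$, the radical $R$ has rank $1$ \cite{Gabrielov}.

\subsection{The kernel of the variation}

From here until Section \ref{sec:surfaces} we assume $n \geq 3$, unless stated otherwise. An embedded disc in $F$ gives a homomorphism $\Theta_{2n+1} = \pi_0\Diff_\partial(D^{2n}) \to \cI$ with central image, and
\begin{equation}\label{eq:sum}
M(\varphi\Sigma) \cong M(\varphi) \# \Sigma \qquad (\varphi \in \Gamma,\ \Sigma \in \Theta_{2n+1}).
\end{equation}

Let $S\pi_n\SO(n)$ be the image of $\pi_n\SO(n) \to \pi_n\SO(n+1)$. Given $\varphi \in \cI$ and a class $x \in H^* = H_n(F,\partial F;\bZ)$ represented by a properly embedded $n$-disc, one can isotope $\varphi$ to fix this disc pointwise. Its derivative normal to the disc is then an element of $\pi_n\SO(n)$, and we write $\chi(\varphi)(x)$ for its image in $S\pi_n\SO(n)$.

\begin{theorem}[Kauffman--Krylov \cite{KK}]\label{thm:KK}
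This defines an exact sequence
$$0 \lra \Theta_{2n+1} \lra \cI \overset{\chi}\lra \Hom(H^*, S\pi_n\SO(n)) \lra 0.$$
\end{theorem}

They work with pseudo-isotopy classes, which here agree with isotopy classes by Cerf's theorem \cite{Cerf}. Let $K_n$ be the kernel of $S\pi_n\SO(n) \to \pi_n\SO$. Then
\begin{equation}\label{eq:K}
K_n \cong \begin{cases} 0 & n \text{ odd, or } n=6,\\ \bZ/2 & \text{otherwise.}\end{cases}
\end{equation}
Indeed, the kernel of $\pi_n\SO(n+1) \to \pi_n\SO$ is generated by $TS^{n+1}$. For odd $n$ no non-zero multiple of this comes from $\pi_n\SO(n)$, because of the Euler class. For even $n$ it does come from $\pi_n\SO(n)$, and has order $2$ unless $S^{n+1}$ is parallelisable.

\section{Upper bounds: framings and bordism}\label{sec:upper}

In this section we construct $\beta$, show that $\Mon_f$ lies in its kernel, and record what preserving the framing implies about $\var$ and $\chi$.

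\subsection{The stable framing}

The normal bundle of a smooth fibre $F_u \subset \bC^{n+1}$ is trivialised by $df_u$, which gives a stable framing of $F_u$ depending continuously on $u \in S \setminus D$. Near $\partial F_u$ it is defined for every $u \in S$, so there it can be deformed to be constant in our trivialisation. Hence
$$\Mon_f \leq \Gamma^\ell.$$
We also have $\Theta_{2n+1} \leq \Gamma^\ell$: the stable derivative of an element of $\pi_0\Diff_\partial(D^{2n})$ is the clutching function of the stable tangent bundle of the corresponding homotopy sphere, and homotopy spheres are stably parallelisable \cite{KM}.

\begin{lemma}\label{lem:chi}
If $\varphi \in \cI \cap \Gamma^\ell$ then $\chi(\varphi)$ takes values in $K_n$.
\end{lemma}
\begin{proof}
The framings $\varphi^*\ell$ and $\ell$ differ by a map $F/\partial F \to \SO$, which is nullhomotopic. Its restriction to a disc which represents $x$ and is fixed by $\varphi$ is the stabilisation of $\chi(\varphi)(x)$.
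\end{proof}

The framing $\ell$ induces a stable framing of $\hF$. For odd $n$ the latter determines a quadratic refinement $q : \hH \to \bZ/2$, the Kervaire form, which depends only on the homotopy class of the framing \cite{Browder}. Let $V^q(L) \leq V(L)$ be the subgroup preserving $q$.

\begin{lemma}\label{lem:q}
If $n$ is odd then $\var(\Gamma^\ell) \leq V^q(H)$, and $q(\delta)=1$ for all $\delta \in \Delta$.
\end{lemma}
\begin{proof}
A homotopy from $\varphi^*\ell$ to $\ell$ relative to $\partial F$ extends over $\hF$, which gives the first claim. In particular $T_\delta$ preserves $q$. As $\delta$ is primitive in $\hH$ there is a $z$ with $\lambda(z,\delta)=1$, and then $q(z) = q(z+\delta) = q(z)+q(\delta)+1$.
\end{proof}

So $q$ restricts on $H$ to the quadratic refinement of Theorem \ref{thm:skew}.

\subsection{The bordism invariant}

Let $\varphi \in \Gamma^\ell$. A homotopy from $\varphi^*\ell$ to $\ell$ relative to $\partial F$ stably frames the vertical tangent bundle of the mapping torus. Give the base circle the stable framing it has as the boundary of $D^2$. The resulting framing of the mapping torus extends as a product over $\partial F \times D^2$, and we let $\beta(\varphi) \in \Coker(J)_{2n+1}$ be the class of the framed manifold $M(\varphi)$.

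\begin{proposition}\label{prop:beta}
The map $\beta$ is a well-defined homomorphism, which vanishes on $\Mon_f$. Its restriction to $\Theta_{2n+1}$ is surjective with kernel $\bP_{2n+2}$.
\end{proposition}
\begin{proof}
Another homotopy changes the framing of $M(\varphi)$ by a map
$$M(\varphi) \lra \Sigma(F/\partial F) \overset{g}\lra \SO,$$
where the first arrow collapses one page and $\partial F \times D^2$. The framed bordism class therefore changes by an element in the image of
$$\pi^s_{2n+1}(\Sigma(F/\partial F)) \overset{g_*}\lra \pi^s_{2n+1}(\SO) \lra \pi^s_{2n+1},$$
the second map being the stable extension of the $J$-homomorphism. The space $\Sigma(F/\partial F)$ is $n$-connected, so by Freudenthal's theorem its $(2n+1)$st homotopy group surjects onto its $(2n+1)$st stable homotopy group. The change thus lies in $J(\pi_{2n+1}\SO)$, and $\beta$ is well-defined.

Given $\varphi$ and $\psi$, with chosen homotopies, form the corresponding fibrewise framed $F$-bundle over a pair of pants in $\partial D^3$. Its union with $\partial F \times D^3$ is a framed bordism from $M(\varphi) \sqcup M(\psi)$ to $M(\varphi\psi)$. So $\beta$ is a homomorphism.

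Suppose $\varphi$ is the monodromy along a smooth loop in $S \setminus D$, and extend the loop to a smooth map $u : D^2 \to S$. By Sard's theorem, after a small change of the constant term, $0$ is a regular value of $(z,w) \mapsto f_{u(w)}(z)$ on $B \times D^2$. Its preimage is a stably framed manifold whose boundary is $M(\varphi)$, framed as above. So $\beta(\varphi)=0$.

Finally, for $\Sigma \in \Theta_{2n+1}$ we can take the homotopy to be supported in a disc. Then $M(\Sigma)$ is the framed connected sum of $\partial(F \times D^2)$ with $\Sigma$, for some framing of $\Sigma$. Thus $\beta$ restricts to the map $\Theta_{2n+1} \to \Coker(J)_{2n+1}$ of Kervaire and Milnor, which has kernel $\bP_{2n+2}$ and in odd dimensions is onto \cite{KM}.
\end{proof}

\section{Lower bounds: monodromies with trivial variation}\label{sec:lower1}

We now show that on $\cI$ the constraints just found are the only ones.

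\subsection{Homotopy spheres}

For $n=3$ the following is due to Krylov \cite{Krylov}, see also \cite{RW}, and for even $n$ it is contained in the calculation of the order of a Dehn twist \cite{KeatingRW}. Open books give a short argument for all $n$, in the manner of \cite{Stevens, KK}.

\begin{proposition}\label{prop:bP}
If $\mu \geq 2$ then $\bP_{2n+2} \leq \Mon_f$.
\end{proposition}
\begin{proof}
It is enough to prove this for one singularity to which $f$ deforms.

For even $n$ take $A_1$, so that $h$ is a Dehn twist. Its variation $T_\delta$ is an involution, so $h^2 \in \cI \cap \Gamma^\ell$. By Lemma \ref{lem:chi} and \eqref{eq:K} we have $\chi(h^4)=0$, so $h^4 = \Sigma$ for some $\Sigma \in \Theta_{2n+1}$. By \eqref{eq:sum} we have $M(h^5) \cong M(h) \# \Sigma \cong \Sigma$, so by \eqref{eq:link} $\Sigma$ is the link of
$$z_0^2 + \cdots + z_n^2 + w^5.$$

For odd $n$ take $A_2$. Here $H$ is unimodular, so $R=0$, and $h$ acts on $H$ with order $6$. Thus $h^6 \in \cI \cap \Gamma^\ell$, and as $K_n=0$ we have $h^6=\Sigma \in \Theta_{2n+1}$. Now $M(h^5) \cong M(h^{-1}) \# \Sigma \cong \Sigma$, so $\Sigma$ is the link of
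$$z_0^3 + z_1^2 + \cdots + z_n^2 + w^5.$$

By Brieskorn \cite{Brieskorn} these two links are the Kervaire sphere and the Milnor sphere respectively, and so generate $\bP_{2n+2}$.
\end{proof}

Together with Proposition \ref{prop:beta} this proves Theorem \ref{thm:B} (i).

\subsection{Squares of Dehn twists}

\begin{lemma}\label{lem:square}
Let $n \neq 6$ be even, and $\kappa$ be the non-zero element of $K_n$. If $\tau$ is the Dehn twist along a vanishing cycle of class $\delta$, then $\chi(\tau^2)(x) = x(\delta)\kappa$ for all $x \in H^*$.
\end{lemma}
\begin{proof}
First let $f$ be of type $A_1$, so that $F$ is the disc cotangent bundle of $S^n$ and $H^*$ is generated by a fibre. By Lemma \ref{lem:chi} we must show that $\chi(\tau^2) \neq 0$. Otherwise $\tau^2 \in \Theta_{2n+1}$, and $M(\tau^2)$ is homotopy equivalent to $M(\mathrm{id}) = \partial(F \times D^2) \cong S^n \times S^{n+1}$. But by \eqref{eq:link} it is the unit tangent bundle of $S^{n+1}$, which has the homotopy type of this product only if $n+1 \in \{1,3,7\}$ \cite{JW, Adams}.

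In general choose a basis $x_1, \ldots, x_\mu$ of $H^*$ with $x_1(\delta)=1$ and $x_i(\delta)=0$ for $i>1$. After sliding handles it is represented by the cocores of a handle decomposition of $F$. By the Whitney trick, the first disc can be isotoped to meet a neighbourhood of the vanishing cycle supporting $\tau$ in one cotangent fibre, and each of the others to miss it. The formula then holds on this basis by the first case.
\end{proof}

\begin{proposition}\label{prop:reduction}
Let $\mu \geq 2$. A class $\varphi \in \Gamma^\ell$ lies in $\Mon_f$ if and only if $\beta(\varphi)=0$ and $\var(\varphi) \in G$. Moreover there is an exact sequence
$$0 \lra \bP_{2n+2} \lra \Mon_f \cap \cI \overset{\chi}\lra H \otimes K_n \lra 0.$$
\end{proposition}
\begin{proof}
As $\Delta$ generates $H$, Lemmas \ref{lem:chi} and \ref{lem:square} show that $\Mon_f \cap \cI$ and $\Gamma^\ell \cap \cI$ both have image $\Hom(H^*,K_n) = H \otimes K_n$ under $\chi$. The exact sequence follows from Theorems \ref{thm:KK} and \ref{thm:B} (i).

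The two conditions are necessary by Proposition \ref{prop:beta}. If they hold, then after multiplying $\varphi$ by a monodromy we may assume that $\varphi \in \cI$, and after multiplying by another that $\chi(\varphi)=0$. Then $\varphi \in \Theta_{2n+1}$ and still $\beta(\varphi)=0$, so $\varphi \in \bP_{2n+2} \leq \Mon_f$.
\end{proof}

\section{Lower bounds: variations of monodromies}\label{sec:lower2}

To prove Theorem \ref{thm:A} it remains to identify $G \leq V(H)$. This is a question about lattices, and in this section $n=2$ is allowed.

\subsection{Odd dimensions}

\begin{proposition}\label{prop:odd}
If $n$ is odd and $f$ is not of type $A_\mu$ or $D_\mu$, then $G = V^q(H)$.
\end{proposition}

Let $U \leq H$ be the Milnor lattice of an $E_6$-singularity to which $f$ deforms. It is unimodular of rank $6$. For a primitive sublattice $L$ with $U \leq L \leq H$, let $G(L) \leq V^q(L)$ be generated by the $T_\delta$ with
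$$\delta \in L, \qquad q(\delta)=1, \qquad \lambda(\delta,L)=\bZ.$$
By Theorem \ref{thm:skew} (ii) we have $G(H)=G$. We will show that $G(L) = V^q(L)$ by induction on the rank of $L$.

Call $(e,e')$ a \emph{hyperbolic pair} if $\lambda(e',e)=1$ and $q(e)=q(e')=0$. Unimodular skew lattices with a quadratic refinement are classified by their rank and Arf invariant. So one of rank $4$ contains a hyperbolic pair, and also contains a unimodular plane with a basis $a_1, a_2$ having $q(a_1)=q(a_2)=1$.

Given a hyperbolic pair, a vector $a \in e^\perp$, and $c \in \bZ$, define the Eichler transformation
$$E_e(a,c)(z) := z + \lambda(z,e)a + \big(\lambda(z,a) + c\lambda(z,e)\big)e.$$
Direct calculation gives
\begin{align}
E_e(a,c)E_e(b,d) &= E_e(a+b,\, c+d+\lambda(b,a)), \label{eq:E1}\\
E_e(a+ke,c) &= E_e(a,\,c+2k), \label{eq:E2}\\
T_{a \pm e} T_a^{-1} &= E_e(\pm a,1). \label{eq:E3}
\end{align}

\begin{lemma}\label{lem:eichler}
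If $(e,e')$ is a hyperbolic pair in $U$, $a \in L \cap e^\perp$, and $c \equiv q(a) \bmod 2$, then $E_e(a,c) \in G(L)$.
\end{lemma}
\begin{proof}
Let $U_0$ and $L_0$ be the orthogonal complements of $\langle e,e'\rangle$ in $U$ and in $L$. By \eqref{eq:E2} we may assume that $a \in L_0$. Call $b \in L_0$ \emph{good} if $q(b)=1$ and $\lambda(b,U_0)=\bZ$.

We claim that good vectors generate $L_0$. Split $U_0$ as $\langle a_1,a_2\rangle \oplus P$, with $a_1$ and $a_2$ as above. Either $P$ has a basis of good vectors, or it is spanned by a hyperbolic pair $(p,p')$, in which case $p+a_1$ and $p'+a_1$ are good. So good vectors generate $U_0$. If $b \in L \cap U^\perp$, choose a primitive $u \in U_0$ with $q(u)=1+q(b)$; then $b+u$ is good. This proves the claim.

If $b$ is good then $T_b$, $T_{b+e}$, and $T_{b-e}$ are among the generators of $G(L)$. By \eqref{eq:E3} and \eqref{eq:E1} this group contains $E_e(b,1)$, $E_e(-b,1)$, and their product $E_e(0,2)$. Writing $a$ as a sum of good vectors, \eqref{eq:E1} shows that it contains $E_e(a,c')$ for some $c' \equiv q(a) \bmod 2$. Multiplying by a power of $E_e(0,2)$ gives $E_e(a,c)$.
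\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:odd}]
If $L=U$ then $V^q(L) = \mathrm{Aut}(U,\lambda,q)$, which equals $G(L)$ by Theorem \ref{thm:skew} (iii). Otherwise $L \cap U^\perp$ is a non-zero primitive sublattice of the unimodular lattice $U^\perp$, so we can choose $x \in U^\perp$ with $\lambda(x,L)=\bZ$. Let $g \in V^q(L)$ and put $y := gx$. Then
$$y - x \in L, \qquad q(y)=q(x), \qquad \lambda(y,L)=\bZ.$$
We will find an element of $G(L)$ taking $y$ to $x$.

The component of $y$ in $U$ lies in a unimodular plane, whose complement in $U$ has rank $4$. So $U$ contains a hyperbolic pair $(e,e')$ orthogonal to $y$, and it is orthogonal to $x$ too. For $z \in \{x,y\}$ choose $b \in L$ orthogonal to $e$ and $e'$, with $\lambda(z,b)=1$. Then $E_{e'}(b,c)(z) = z+e'$ for any $c$. By Lemma \ref{lem:eichler} for the hyperbolic pair $(e',-e)$, the vectors $z$ and $z+e'$ therefore lie in the same $G(L)$-orbit.

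Put $x' := x+e'$, $y' := y+e'$, and $a := x-y \in L \cap e^\perp$. As $x' = y'+a$ and $q(x')=q(y')$, we have $q(a) \equiv \lambda(y',a) \bmod 2$. So $E_e(a,-\lambda(y',a))$ lies in $G(L)$, and as $\lambda(y',e)=1$ it sends $y'$ to $x'$.

Hence there is a $g' \in G(L)$ such that $g'g$ fixes $x$. Then $(g'g-1)\hH$ is orthogonal to $x$, so $g'g \in V^q(L \cap x^\perp)$. The lattice $L \cap x^\perp$ is primitive, contains $U$, and has smaller rank than $L$. By induction $g'g \in G(L \cap x^\perp) \leq G(L)$, so $g \in G(L)$.
\end{proof}

\subsection{Odd dimensions: types $A$ and $D$}

\begin{proposition}\label{prop:AD}
If $n$ is odd and $f$ is of type $A_\mu$ or $D_\mu$ with $\mu \geq 2$, then $G$ contains every $g \in V(H)$ which is the identity modulo $2$.
\end{proposition}
\begin{proof}
Choose a distinguished basis $\delta_1, \ldots, \delta_\mu$ of vanishing cycles whose intersections are given by the Dynkin diagram. The $T_{\delta_i}$ generate $G$, and their product is $\var(h)$.

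First suppose that $g \in V(R)$, so that it is given by a symmetric matrix $(c_{ik})$ with even entries. For a subdiagram of type $A_{2k+1}$, with vertices $\gamma_1, \ldots, \gamma_{2k+1}$ in order, the span of the $\gamma_i$ has radical $\bZ r$, where $r = \gamma_1 \pm \gamma_3 \pm \cdots \pm \gamma_{2k+1}$. We have
$$(T_{\gamma_1} \cdots T_{\gamma_{2k+1}})^{2k+2} = T_r^2.$$
Indeed, the variation of the left-hand side depends only on the numbers $\lambda(\gamma_i,\gamma_l)$, so may be read off from the chain relation on a surface \cite[Section 4.4]{FM}. Now $R$ is as follows.
\begin{itemize}
\item For $A_\mu$ it is zero if $\mu$ is even, and is spanned by the vector $r$ of the whole diagram if $\mu$ is odd.
\item For $D_\mu$ with $\mu$ odd it is spanned by the vector $r_0$ of the $A_3$-subdiagram formed by the fork.
\item For $D_\mu$ with $\mu$ even it has as a basis the vectors $r_1$ and $r_2$ of the two $A_{\mu-1}$-subdiagrams obtained by deleting one end of the fork, and with suitable signs $r_1-r_2=r_0$.
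\end{itemize}
In each case the tensors $r \otimes r$, for the listed vectors $r$, generate the symmetric tensors in $R \otimes R$. So $g$ is a product of the $T_r^{\pm 2}$, and lies in $G$.

For general $g$ we have $(g-1)\hH \subset H \cap 2\hH = 2H$, so $g$ acts trivially on $H^*/j(2H)$. By Theorem \ref{thm:skew} (i) there is a word $g'$ in the $T_{\delta_i}$ which agrees with $g$ on $H$. Modulo $2$ the $T_{\delta_i}$ are involutions satisfying the braid relations, so they define an action of the Weyl group $W$ on $\hH/2\hH$. The submodule $H/2H$ is $Q/2Q$, where $Q$ is the root lattice. Thus the element $w \in W$ given by the word $g'$ acts trivially on $Q/2Q$. Two roots which are congruent modulo $2Q$ are equal up to sign, and the diagram is connected, so $w = \pm 1$.

We can have $w=-1$ only for $D_\mu$ with $\mu$ even. In that case $-1$ is the $(\mu-1)$st power of the Coxeter element. The eigenvalues of $h$ on $H$ are the negatives of those of the Coxeter element, and $h$ acts on $H$ with finite order, so $h^{\mu-1}$ acts trivially on $H$. Multiplying $g'$ by $\var(h)^{\mu-1}$ if necessary, we may therefore assume that $w=1$. Then $g^{-1}g'$ lies in $V(R)$ and is the identity modulo $2$, so it lies in $G$ by the first case.
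\end{proof}

\subsection{Even dimensions}

\begin{proposition}\label{prop:even}
Let $n$ be even. Then $V(R) \leq G$. If $f$ is not a cusp, then $G$ consists of the elements of $V(H)$ whose restriction to $H$ is positive.
\end{proposition}
\begin{proof}
If $R$ has rank at most $1$ then $V(R)$ is trivial by Lemma \ref{lem:V} (iii). So for the first claim we may assume that $f$ is not a cusp and $\mu \geq 2$. For $r \in R$ and $a \in H$ put
$$E_r(a)(z) := z + \lambda(z,r)a - \lambda(z,a)r - \tfrac{1}{2}\lambda(a,a)\lambda(z,r)r.$$
Then $E_r(a)E_r(b) = E_r(a+b)$. If $\delta \in \Delta$ then $\delta+r \in \Delta$ by Theorem \ref{thm:sym}, and
$$T_{\delta+r}T_\delta(z) = z + \lambda(z,\delta)\delta + \big(\lambda(z,r)-\lambda(z,\delta)\big)(\delta+r) = E_r(\delta)(z).$$
As $\Delta$ generates $H$, it follows that $E_r(a) \in G$ for all $a \in H$. For $s \in R$ we have $E_r(s)(z) = z + \lambda(z,r)s - \lambda(z,s)r$, and these maps generate $V(R)$ by Lemma \ref{lem:V} (iii).

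Each $T_\delta$ is a reflection in a vector of negative square, so is positive on $H$. Conversely, if $f$ is not a cusp and $g \in V(H)$ is positive on $H$, then by Lemma \ref{lem:V} (ii) and Theorem \ref{thm:sym} it agrees on $H$ with some $g' \in G$. Then $g^{-1}g' \in V(R) \leq G$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

We have $\Mon_f \leq \Gamma^\ell$, so by Proposition \ref{prop:reduction} we must check that for $\varphi \in \Gamma^\ell$ the condition listed in Theorem \ref{thm:A} is equivalent to $\var(\varphi) \in G$. In case (i) this is Lemma \ref{lem:q} and Proposition \ref{prop:odd}. In case (ii) it is Proposition \ref{prop:AD}. In cases (iii) and (iv) it is Proposition \ref{prop:even}. \qed

\begin{corollary}\label{cor:index}
Let $n \geq 3$ and $\mu \geq 2$, and if $n$ is even let $f$ not be a cusp. Then $\Mon_f$ has finite index in $\Gamma$ if and only if $n \not\equiv 3 \bmod 4$.
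\end{corollary}
\begin{proof}
By Theorem \ref{thm:A} it has finite index in $\Gamma^\ell$. The homotopy classes of stable framings of $F$ agreeing with $\ell$ on $\partial F$ form a torsor for $[F/\partial F,\SO]$. As $F/\partial F$ has cells of dimensions $0$, $n$, and $2n$, this group is finite unless $n \equiv 3 \bmod 4$. If $n \equiv 3 \bmod 4$ then $S\pi_n\SO(n)$ is infinite and $K_n=0$, so $\cI \cap \Gamma^\ell$ has infinite index in $\cI$ by Theorem \ref{thm:KK} and Lemma \ref{lem:chi}.
\end{proof}

\begin{remark}
Let $n \geq 4$ be even and $f$ be a simple singularity with $\mu \geq 2$. Then $G$ is its Weyl group $W$, and Proposition \ref{prop:reduction} shows that $\Mon_f$ is finite, of order $|W| \cdot |K_n|^\mu \cdot |\bP_{2n+2}|$.
\end{remark}

\section{Proof of Theorem \ref{thm:B}: signatures}

Part (i) was proved in Section \ref{sec:lower1}, so let $n \geq 3$ be odd. We use Deligne's theorem on central extensions, in the way it is used by Krannich and Randal-Williams \cite{KrannichRW} and in \cite{RW}.

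The universal cover of $\Sp_4(\bR)$ restricts to a central extension of $\Sp_4(\bZ)$ by $\bZ$; let $c \in H^2(\Sp_4(\bZ);\bZ)$ be its class. Deligne \cite{Deligne} proved that every subgroup of finite index in this extension contains $2\bZ$.

\begin{lemma}\label{lem:deligne}
If $\Lambda \leq \Sp_4(\bZ)$ has finite index, then $c$ takes the value $2$ on $H_2(\Lambda;\bZ)$.
\end{lemma}
\begin{proof}
Otherwise all its values are divisible by some $m \geq 3$, and the reduction of $c$ modulo $m$ lies in $\mathrm{Ext}(H_1(\Lambda;\bZ),\bZ/m)$. It then vanishes on the preimage in $\Lambda$ of a torsion-free subgroup of finite index in $H_1(\Lambda;\bZ)$. A splitting there gives a subgroup of finite index in the extension which meets $\bZ$ in $m\bZ$, contradicting Deligne's theorem.
\end{proof}

For the next lemma let $f$ be of type $A_4$. Then $H$ is unimodular of rank $4$, so $V(H) = \Sp_4(\bZ)$. Write $\Sigma_{\mathrm{Mil}}$ for the Milnor sphere, which generates $\bP_{2n+2}$.

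\begin{lemma}\label{lem:signature}
Suppose that $\varphi_i, \psi_i \in \Gamma^\ell$ satisfy $\prod_{i=1}^k [\varphi_i,\psi_i] = \Sigma \in \Theta_{2n+1}$. Let $C$ be the closed surface of genus $k$, and $\rho : \pi_1(C) \to \Sp_4(\bZ)$ be the representation they define. Then $2\Sigma'=\pm\langle \rho^*c,[C]\rangle$ for an integer $\Sigma'$ with $\Sigma = \Sigma' \cdot \Sigma_{\mathrm{Mil}}$.
\end{lemma}
\begin{proof}
Extending the $\varphi_i$ and $\psi_i$ by the identity gives a smooth $\hF$-bundle $P$ over $C \setminus \mathrm{int}(D^2)$, with boundary $(\hF \times S^1) \# \Sigma$. Glue in $\hF \times D^2$ along the complement of a ball in its boundary, to get a smooth manifold $N$ with boundary $\Sigma$. By the Alexander trick, coning off $\partial N$ gives a topological $\hF$-bundle over $C$, whose monodromy on $\hH$ is the sum of $\rho$ and a trivial representation. By Meyer's formula \cite{Meyer} the signature of $N$ is $\pm 4\langle \rho^*c,[C]\rangle$.

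The base of $P$ is homotopy equivalent to a wedge of circles, and the $\varphi_i$ and $\psi_i$ preserve $\ell$. So the vertical tangent bundle of $P$ has a stable framing which is constant on the second half $F^-$ of $\hF$. With a stable framing of $C$ this frames $P \cup (F^- \times D^2)$. Up to homotopy $N$ is obtained from this subspace by attaching cells of dimension at least $n+2$, so the stable tangent bundle of $N$ lifts to the $(n+1)$-connected cover of $B\SO$.

By surgery in the interior, retaining such a lift, we can make $N$ be $n$-connected without changing its signature. It then has the homotopy type of a wedge of $(n+1)$-spheres, so is parallelisable. By \cite{KM} its signature is $8\Sigma'$ for an integer $\Sigma'$, and its boundary is $\Sigma' \cdot \Sigma_{\mathrm{Mil}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B} (ii)]
As $K_n=0$, Proposition \ref{prop:reduction} identifies $\Mon_f/\bP_{2n+2}$ with $G \leq \mathrm{GL}(\hH)$, which is residually finite. So it remains to show that every subgroup $E \leq \Mon_f$ of finite index contains $\Sigma_{\mathrm{Mil}}$. As $f$ deforms to $A_4$, by taking the preimage of $E$ we may assume that $f$ is of type $A_4$.

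By Proposition \ref{prop:AD} the group $\Lambda := \var(E)$ has finite index in $\Sp_4(\bZ)$. Lemma \ref{lem:deligne} provides a closed oriented surface $C$ and a representation $\rho : \pi_1(C) \to \Lambda$ with $\langle \rho^*c,[C]\rangle=2$. Lift the images of the standard generators to elements $\varphi_i, \psi_i \in E$. Then $\prod_i [\varphi_i,\psi_i] \in E$ has trivial variation, so lies in $\bP_{2n+2}$, and by Lemma \ref{lem:signature} it is $\pm\Sigma_{\mathrm{Mil}}$.
\end{proof}

\section{Proof of Theorem \ref{thm:C}: surfaces}\label{sec:surfaces}

Let $n=2$. The manifold $F$ is simply connected and has connected boundary. For such 4-manifolds Orson and Powell \cite[Theorem A]{OP}, building on work of Saeki \cite{Saeki}, show that two homeomorphisms which fix the boundary and have the same variation are isotopic relative to the boundary. So (iii) implies (i) by Proposition \ref{prop:even}, and clearly (i) implies (ii).

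To see that (ii) implies (iii) we reduce to the familiar gauge-theoretic constraint on diffeomorphisms of closed algebraic surfaces, as in \cite{EO}. By finite determinacy there is a surface in $\mathbb{CP}^3$, of some degree $d \geq 5$, having a singular point equivalent to that of $f$. A nearby smooth surface $Y$ of degree $d$ contains $F$ inside an affine chart. Extend a diffeomorphism $\varphi$ of $F$ by the identity to $Y$, let $g$ be its action on $H_2(Y;\bR)$, and let $L \leq H_2(Y;\bR)$ be the image of $H \otimes \bR$. The image of $g-1$ lies in $L$, so $g$ fixes $L^\perp$ pointwise, as in Lemma \ref{lem:V}.

The canonical class of $Y$ is a multiple of the hyperplane at infinity, so lies in $L^\perp$ and is fixed by $g$. As $Y$ is simply connected, the canonical $\mathrm{Spin}^c$-structure is preserved. We have $b_2^+(Y)>1$, and the Seiberg--Witten invariant of this $\mathrm{Spin}^c$-structure is $\pm 1$ \cite{Witten}. This invariant changes sign with the orientation of a maximal positive definite subspace, so $g$ is a positive isometry of $H_2(Y;\bR)$.

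Finally, write $L = L_0 \oplus R'$, where $R' = L \cap L^\perp$. The form on $L_0 \cong L/R' \cong (H/R) \otimes \bR$ is nondegenerate. Let $g_0$ be the isometry of $H_2(Y;\bR)$ which is induced by $\varphi$ on $L_0$ and is the identity on $L_0^\perp$. Then $g_0^{-1}g$ acts trivially on $R'$, on $L/R'$, and on $H_2(Y;\bR)/L$, so it is unipotent and hence positive. Thus $g_0$ is positive, which is to say that $\varphi$ is positive on $H$. \qed

\begin{thebibliography}{AGZV88}

\bibitem[A'C79]{ACampo}
N.~A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. \textbf{54} (1979), 318--327.

\bibitem[Ada60]{Adams}
J.~F. Adams, \emph{On the non-existence of elements of Hopf invariant one}, Ann. of Math. \textbf{72} (1960), 20--104.

\bibitem[AGZV88]{AGV}
V.~I. Arnold, S.~M. Gusein-Zade, and A.~N. Varchenko, \emph{Singularities of differentiable maps, Vol.~II}, Birkh\"auser, 1988.

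\bibitem[Bea86]{Beauville}
A.~Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. 1194, Springer, 1986, 8--18.

\bibitem[Bri66]{Brieskorn}
E.~Brieskorn, \emph{Beispiele zur Differentialtopologie von Singularit\"aten}, Invent. Math. \textbf{2} (1966), 1--14.

\bibitem[Bro69]{Browder}
W.~Browder, \emph{The Kervaire invariant of framed manifolds and its generalization}, Ann. of Math. \textbf{90} (1969), 157--186.

\bibitem[Cer70]{Cerf}
J.~Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES \textbf{39} (1970), 5--173.

\bibitem[Chm82]{Chmutov}
S.~V. Chmutov, \emph{Monodromy groups of critical points of functions}, Invent. Math. \textbf{67} (1982), 123--131; part II, Invent. Math. \textbf{73} (1983), 491--510.

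\bibitem[Del78]{Deligne}
P.~Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris S\'er. A \textbf{287} (1978), 203--208.

\bibitem[Ebe84]{Ebeling}
W.~Ebeling, \emph{An arithmetic characterisation of the symmetric monodromy groups of singularities}, Invent. Math. \textbf{77} (1984), 85--99.

\bibitem[Ebe20]{EbelingSurvey}
W.~Ebeling, \emph{Distinguished bases and monodromy of complex hypersurface singularities}, Handbook of Geometry and Topology of Singularities I, Springer, 2020.

\bibitem[EO91]{EO}
W.~Ebeling and C.~Okonek, \emph{On the diffeomorphism groups of certain algebraic surfaces}, Enseign. Math. \textbf{37} (1991), 249--262.

\bibitem[FM12]{FM}
B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[Gab74]{Gabrielov}
A.~M. Gabrielov, \emph{Dynkin diagrams of unimodal singularities}, Funct. Anal. Appl. \textbf{8} (1974), 192--196.

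\bibitem[JW54]{JW}
I.~M. James and J.~H.~C. Whitehead, \emph{The homotopy theory of sphere bundles over spheres (I)}, Proc. London Math. Soc. \textbf{4} (1954), 196--218.

\bibitem[Jan83]{Janssen}
W.~A.~M. Janssen, \emph{Skew-symmetric vanishing lattices and their monodromy groups}, Math. Ann. \textbf{266} (1983), 115--133; part II, Math. Ann. \textbf{272} (1985), 17--22.

\bibitem[KK05]{KK}
L.~H. Kauffman and N.~A. Krylov, \emph{Kernel of the variation operator and periodicity of open books}, Topology Appl. \textbf{148} (2005), 183--200.

\bibitem[KeRW23]{KeatingRW}
A.~Keating and O.~Randal-Williams, \emph{On the order of Dehn twists}, New York J. Math. \textbf{29} (2023), 203--212.

\bibitem[KM63]{KM}
M.~A. Kervaire and J.~W. Milnor, \emph{Groups of homotopy spheres: I}, Ann. of Math. \textbf{77} (1963), 504--537.

\bibitem[KrRW20]{KrannichRW}
M.~Krannich and O.~Randal-Williams, \emph{Mapping class groups of simply connected high-dimensional manifolds need not be arithmetic}, C. R. Math. Acad. Sci. Paris \textbf{358} (2020), 469--473.

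\bibitem[Kry03]{Krylov}
N.~A. Krylov, \emph{On the Jacobi group and the mapping class group of $S^3 \times S^3$}, Trans. Amer. Math. Soc. \textbf{355} (2003), 99--117.

\bibitem[Mey72]{Meyer}
W.~Meyer, \emph{Die Signatur von lokalen Koeffizientensystemen und Faserb\"undeln}, Bonner Math. Schriften \textbf{53}, 1972.

\bibitem[Mil68]{Milnor}
J.~Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Studies 61, Princeton University Press, 1968.

\bibitem[OP22]{OP}
P.~Orson and M.~Powell, \emph{Mapping class groups of simply connected 4-manifolds with boundary}, arXiv:2207.05986.

\bibitem[PCS21]{PCS}
P.~Portilla Cuadrado and N.~Salter, \emph{Vanishing cycles, plane curve singularities and framed mapping class groups}, Geom. Topol. \textbf{25} (2021), 3179--3228.

\bibitem[RW25]{RW}
O.~Randal-Williams, \emph{Monodromy and mapping class groups of 3-dimensional hypersurfaces}, Math. Ann. \textbf{391} (2025).

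\bibitem[Sae06]{Saeki}
O.~Saeki, \emph{Stable mapping class groups of 4-manifolds with boundary}, Trans. Amer. Math. Soc. \textbf{358} (2006), 2091--2104.

\bibitem[Ste86]{Stevens}
J.~Stevens, \emph{Periodicity of branched cyclic covers of manifolds with open book decomposition}, Math. Ann. \textbf{273} (1986), 227--239.

\bibitem[Wit94]{Witten}
E.~Witten, \emph{Monopoles and four-manifolds}, Math. Res. Lett. \textbf{1} (1994), 769--796.

\end{thebibliography}

\end{document}
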